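\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fj{\mathfrak{j}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\Spec{\operatorname{Spec}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\rank{\operatorname{rank}}
\def\Um{\operatorname{Um}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\ov#1{\overline{#1}}

\begin{document}

\title[Serre's Splitting Theorem for Monoid Rings]
{Serre's Splitting Theorem for Toric Schemes and Monoid Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $R$ be a commutative Noetherian ring and $A$ an arbitrary
commutative monoid. We prove that every finitely generated projective
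$R[A]$-module of rank greater than $\max(\dim R,1)$ has a free summand
of rank one. This settles a conjecture of Gubeladze, and it applies in
particular to every affine toric scheme over $R$. It is a special case
of a theorem on lifting surjections between projective $R[A]$-modules,
which we deduce from an approximation theorem for unimodular rows.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $R$ be a commutative Noetherian ring, and let $d\ge1$ be an integer
with $\dim R\le d$. By a theorem of Serre \cite{Serre}, a finitely
generated projective $R$-module $P$ of rank $r\ge d$ has a
decomposition
\begin{equation} \label{E1}
P\cong P'\oplus R^{\,r-d}.
\end{equation}
Now let $U_{\sigma,R}=\Spec R[\sigma^\vee\cap M]$ be an affine toric
scheme of relative dimension $n$ over $R$. Au, Huang and Walker
\cite[\S2]{AHW} show that an equivariant vector bundle on
$U_{\sigma,R}$ is a sum of bundles extended from $R$ and twisted by
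characters. Its underlying bundle therefore splits as in \eqref{E1},
however large $n$ is. A bundle without an equivariant structure need
not be extended from $R$, and for such a bundle Serre's theorem gives
only the bound $d+n$.

Gubeladze conjectured that the bound $d$ holds for all projective
modules over $R[A]$, for every cancellative monoid $A$; see \cite{G18}
and \cite{KM}. For polynomial rings this is due to Plumstead
\cite{Plumstead} in one variable and to Bhatwadekar and Roy \cite{BR}
in general. For Laurent polynomial rings it was a question of Bass and
Murthy, answered by Bhatwadekar, Lindel and Rao \cite{BLR}. For toric
varieties over a field it is Anderson's conjecture, proved by Gubeladze
\cite{G88} and extended to Dedekind domains by Swan \cite{Swan}. Over a
general base, special classes of monoids are treated in \cite{KS,KM},
and the best bound known to us for all torsion free cancellative
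monoids of rank $n$ is $\max(1,\dim R+n-1)$, due to Keshari and Mathew
\cite{KM}. The companion problem on the elementary action on
unimodular rows was solved in \cite{G18}.

The main result of this paper, Theorem \ref{Main}, proves the
conjecture, with no hypothesis on the commutative monoid $A$. It shows
more generally that, for finitely generated projective $R[A]$-modules
$P$ and $Q$,
\begin{equation} \label{E2}
\rank P\ge \rank Q+d \quad\Longrightarrow\quad
\text{$Q$ is a direct summand of $P$,}
\end{equation}
and that a surjection $P\to Q$ may be prescribed modulo any monomial
ideal. Taking $Q$ free gives \eqref{E1} over $R[A]$. Taking $P$ free
shows that a projective module of rank $r$ is generated by $r+d$
elements.

The second result, Theorem \ref{Approx}, is the source of the first.
It says that a unimodular row of length greater than $d$, defined on a
punctured neighborhood of a divisor $a=0$ in $U_{\sigma,R}$ with
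$a\in R$, can be approximated $a$-adically by rows that are unimodular
on the whole complement of the divisor. For affine space we obtain this
from a substitution of the kind used by Lindel \cite{Lindel}. To reach
affine space we repeatedly cut a vertex off the cone $\sigma^\vee$, as
in Gubeladze's pyramidal descent \cite{G88}, and extend across a
divisor at infinity, as in the work of Horrocks and Quillen on Serre's
problem (see \cite{Lam}). Over a singular base a projective module need
not extend across that divisor. The new step, Lemma \ref{CutLemma}, is
that a row does extend after an arbitrarily small perturbation, so that
the approximation problem descends along the cut.

\section{Projective Modules over Affine Toric Schemes}

In this section we state the toric case of \eqref{E2}, in a form suited
to induction, and reduce it to the approximation theorem.

All rings are commutative, all modules are finitely generated, and the
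integer $d\ge1$ is fixed. A map $f:P\to Q$ is \emph{surjective modulo}
an ideal $I$ if $Q=f(P)+IQ$. Equivalently, its cokernel is killed by an
element of $1+I$. This condition depends only on the closed set $V(I)$.
A $q\times r$ matrix over a ring $B$ is regarded as a map
$B^r\to B^q$, and $\Um_r(B)$ is the set of surjective $1\times r$
matrices, that is, of unimodular rows. We write $e_1,\dots,e_r$ for the
standard rows, $\pi$ for the matrix with rows $e_1,\dots,e_q$, and
$E_r(B)$ for the group generated by the elementary matrices.

Let $M\cong\Z^n$. By a \emph{cone} we mean an $n$-dimensional rational
polyhedral cone $C\subset M\otimes\R$. These are the duals
$\sigma^\vee$ of the strongly convex cones of \cite{Fulton}. A cone is
\emph{pointed} if it contains no line, and a face of a cone is regarded
as a cone in its own span. We abbreviate $R[C\cap M]$ to $R[C]$, write
$\chi^m$ for its monomials, and let $I_C$ be the ideal spanned by the
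$\chi^m$ with $m$ in the interior of $C$. We use two theorems of
Gubeladze.
\begin{itemize}
\item[(G1)] If $k$ is a field, every projective $k[C]$-module is free
\cite{G88}.
\item[(G2)] If $R$ is Noetherian and $r\ge\max(\dim R+2,3)$, then
$E_r(R[C])$ acts transitively on $\Um_r(R[C])$ \cite{G18}.
\end{itemize}

\begin{theorem} \label{Toric}
Let $R$ be a Noetherian ring of dimension at most $d$, let $J\subset R$
be an ideal, let $B=R[C]$, and let $I$ be either $B$ or $I_C$. Let $Q$
be a projective $B$-module, and let $P$ be a $B$-module such that
$P_\fp$ is free of rank at least $\rank Q_\fp+d$ for every prime $\fp$
of $B$ not containing $J$. If $f:P\to Q$ is surjective modulo $JI$,
then $f+JI\Hom_B(P,Q)$ contains a surjection.
\end{theorem}

Suppose now that $R$ is a Noetherian domain and $a\in R$ is a non-zero
non-unit. For $B=R[C]$, put
$$
B^\circ=(1+aB)^{-1}B,\qquad B^\dagger=B^\circ[1/a],
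$$
and give $B^\dagger$ the ring topology in which the $a^NB^\circ$ form a
basis of neighborhoods of zero. The subring $B_a=R_a[C]$ is dense, and
$B_a\cap a^NB^\circ=a^NB$. Since $a$ lies in the Jacobson radical of
$B^\circ$, the set $\Um_r(B^\dagger)$ is open and $\GL_r(B^\dagger)$ is
a topological group. A row over $B_a$ is unimodular over $B^\dagger$
precisely when the ideal of its entries meets $1+aB$. We write $G_r(B)$
for the closure of $\GL_r(B_a)$ in $\GL_r(B^\dagger)$. It is a subgroup
containing $E_r(B^\dagger)$.

\begin{theorem} \label{Approx}
Let $R$ be a Noetherian domain of dimension at most $d$, let $a\in R$
be a non-zero non-unit, and let $B=R[C]$. Then $\Um_r(B_a)$ is dense in
$\Um_r(B^\dagger)$ for all $r>d$.
\end{theorem}

The two theorems are proved together. For $c\le d$, let $(\mathrm S_c)$
and $(\mathrm A_c)$ denote Theorems \ref{Toric} and \ref{Approx},
respectively, for all cones and all $R$ of dimension at most $c$. The
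statements $(\mathrm S_{-1})$ and $(\mathrm A_0)$ are vacuous. The four
lemmas below show that $(\mathrm S_{c-1})$ and $(\mathrm A_c)$ imply
$(\mathrm S_c)$. In the next section we show that $(\mathrm S_{c-1})$
implies $(\mathrm A_c)$.

\begin{lemma} \label{Orbit}
Suppose Theorem \ref{Approx} holds for $R$, $a$ and $C$. If $r\ge q+d$,
then every surjective $q\times r$ matrix $f$ over $B^\dagger$ equals
$\pi\gamma$ for some $\gamma\in G_r(B)$.
\end{lemma}

\begin{proof}
By Gaussian elimination, a matrix $u\equiv1 \bmod aB^\circ$ is the
product of $\operatorname{diag}(1,\dots,1,\det u)$ and an element of
$E_r(B^\circ)$. Suppose first that $q=1$, and choose $f'\in\Um_r(B_a)$
close to $f$.

If $r=2$, complete $f$ to $\alpha\in\SL_2(B^\dagger)$. Replacing the
first row by $f'$ and dividing the second by the resulting determinant,
we obtain $\alpha'\in\SL_2(B^\dagger)$ close to $\alpha$. Then
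$\alpha'^{-1}\alpha\in E_2(B^\dagger)$ and $f=f'\alpha'^{-1}\alpha$,
while $f'\in e_1\SL_2(B_a)$.

If $r\ge3$, let $R'=((1+aR)^{-1}R)[1/a]$. Every maximal ideal of
$(1+aR)^{-1}R$ contains $a$, so $\dim R'\le d-1$. By (G2) for $R'[C]$
we have $f'\in e_1E_r(B^\dagger)$. Fix a column $g$ with $fg=1$ before
choosing $f'$. Then $u=1+g(f'-f)$ is close to $1$ and $f=f'u^{-1}$. The
matrix $\operatorname{diag}(1,\dots,1,\det u)$ normalizes
$E_r(B^\dagger)$ and fixes $e_1$, so $f\in e_1E_r(B^\dagger)$.

For $q>1$, we may now assume the first row of $f$ is $e_1$. Deleting
the first row and column leaves a surjective matrix, which by induction
we may assume is standard. Elementary column operations then clear the
rest of the first column.
\end{proof}

The next lemma is a known consequence of (G1); compare \cite{Swan}.

\begin{lemma} \label{Field}
Let $k$ be a field, let $B=k[C]$, and suppose $I=I_C$ is a proper
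ideal. Every surjective $q\times r$ matrix over $B/I$ is the reduction
of $\pi\gamma$ for some $\gamma\in\GL_r(B)$.
\end{lemma}

\begin{proof}
The ring $k+I=k\times_{B/I}B$ is the filtered union of the rings
$k[C']$ with $C'\setminus\{0\}$ in the interior of $C$. Its projective
modules are therefore free. Apply this to the module obtained by Milnor
patching \cite[\S2]{Milnor} from an element of $\GL_r(B/I)$. It shows
that this element is a product of images of elements of $\GL_r(k)$ and
$\GL_r(B)$. Thus $\GL_r(B)\to\GL_r(B/I)$ is onto.

It remains to see that projective $B/I$-modules are free, for then the
given matrix has free kernel and can be completed. List the proper
faces $F_1,\dots,F_s$ of $C$ by non-decreasing dimension, and let $B_j$
be the quotient of $B$ by the monomials outside $F_1\cup\dots\cup F_j$.
Then $B_1=k[F_1]$ and $B_s=B/I$, and $B_j$ is the fiber product of
$B_{j-1}$ and $k[F_j]$ over $k[F_j]/I_{F_j}$. Freeness follows by
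induction on $j$, using (G1), Milnor patching and the first paragraph
for $F_j$.
\end{proof}

\begin{lemma} \label{Extend}
In the situation of Theorem \ref{Toric}, let $\fa\subset R$ be an ideal
such that the theorem holds over $R/\fa$. Then $f+JI\Hom_B(P,Q)$
contains a map that is surjective modulo $\fa$, and hence modulo
$\fa JI$.
\end{lemma}

\begin{proof}
The cokernel of $\Hom_B(P,Q)\to\Hom_B(P/\fa P,Q/\fa Q)$ is supported on
$V(JB)$, so it is killed by some $J^N$. Apply the theorem over $R/\fa$
with the ideal $J^{N+1}$. The correction it provides lifts to
$JI\Hom_B(P,Q)$.
\end{proof}

\begin{lemma} \label{Reduce}
The statements $(\mathrm S_{c-1})$ and $(\mathrm A_c)$ imply
$(\mathrm S_c)$.
\end{lemma}

\begin{proof}
It suffices to treat domains. Indeed, we can then apply Lemma
\ref{Extend} to each minimal prime $\fa$ of $R$ in turn, replacing $J$
by $\fa J$ each time. So let $R$ be a domain with fraction field $k$.
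We may assume $J\ne0$ and $Q\ne0$. By (G1) and Lemma \ref{Field}, the
modules $P\otimes_Rk$ and $Q\otimes_Rk$ have bases in which
$f\equiv\pi\bmod I$. (This condition is empty if $I=B$.) If $R=k$, then
$\pi$ is the required surjection.

Otherwise choose a non-zero non-unit $a\in J$ such that these are bases
of $P_a$ and $Q_a$ and the congruence holds over $B_a$. By Lemma
\ref{Extend} and $(\mathrm S_{c-1})$ we may assume that $f$ is
surjective modulo $a$. Its matrix is then surjective over $B^\dagger$.

We claim that $f$ is a limit of surjective matrices $f'$ over $B_a$
with $f'\equiv\pi\bmod I$. This proves the lemma. The entries of $f'-f$
lie in $I_a\cap a^NB=a^NI$ with $N$ as large as we please, so that $f'$
is the localization of an element of $f+aI\Hom_B(P,Q)$. That element is
surjective both modulo $a$ and after inverting $a$.

If $I=B$, the claim follows from Lemma \ref{Orbit}. Suppose $I\ne B$.
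The entries of $f$ lie in the ring $R_a+I_a$. Let $\fm$ be the ideal of
this ring generated by the maximal minors of $f$. The leading minor is
$1-\beta$ with $\beta\in I_a$, and $\fm B_a$ contains some $1-ay$ with
$y\in B$. Since $\beta B_a\subset I_a$, we have
$$
1-(ay)^j\beta=(1-\beta)+\beta\bigl(1-(ay)^j\bigr)\in\fm,
$$
and for large $j$ this element lies in $1+aI$. Only finitely many
monomials occur in $f$ and in an expression of this element as a
combination of the minors. Hence there is a cone $C'$, with
$C'\setminus\{0\}$ in the interior of $C$, such that $f$ is defined
over $R_a[C']$ and is surjective over $R[C']^\dagger$.

By Lemma \ref{Orbit}, $f=\pi\gamma$ with $\gamma\in G_r(R[C'])$. As
$C'$ is pointed, setting $\chi^m=0$ for all $m\ne0$ is a continuous
ring homomorphism, which we write as evaluation at $0$. We have
$\pi\gamma(0)=\pi$. When $\gamma'\in\GL_r(R_a[C'])$ tends to $\gamma$,
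the matrices $f'=\pi\gamma'(0)^{-1}\gamma'$ therefore tend to $f$. They
are surjective and satisfy $f'(0)=\pi$, which proves the claim.
\end{proof}

\section{The Approximation of Unimodular Rows}

In this section we assume $(\mathrm S_{c-1})$ and prove
$(\mathrm A_c)$. Throughout, $R$ denotes a Noetherian domain of
dimension at most $c$, the element $a\in R$ is a non-zero non-unit, and
$r>d$. We begin with affine space.

\begin{lemma} \label{Poly}
Theorem \ref{Approx} holds for $B=R[x_1,\dots,x_n]$.
\end{lemma}

\begin{proof}
Let $f\in\Um_r(B^\dagger)$. We are free to make small changes in $f$,
so we may assume its entries lie in $B_a$. If $n>0$, then by induction
on $n$ we may also assume that $f|_{x_n=0}$ is unimodular over
$R_a[x_1,\dots,x_{n-1}]$.

For $j=1,\dots,r$ in turn, add to $f_j$ an element of $a^Nx_nB$, with
$N$ large, so that it avoids those minimal primes of
$(f_1,\dots,f_{j-1})B_a$ that do not contain $x_n$. This is possible by
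prime avoidance. No prime containing $\fa=(f_1,\dots,f_r)B_a$ contains
$x_n$, so all such primes have height at least $r>\dim R$. If $n=0$,
the same argument with $x_n$ replaced by $1$ shows that $f$ is
unimodular.

Let $n>0$. By Suslin's monic polynomial theorem \cite[Ch.~III]{Lam}, an
ideal of $B$ of height greater than $\dim R$ contains a polynomial
monic in $x_n$, after a change of variables
$x_i\mapsto x_i+x_n^{N_i}$ for $i<n$. Such a change does not alter
$f|_{x_n=0}$. So we may assume that $B/(\fa\cap B)$ is finite over
$B_0=R[x_1,\dots,x_{n-1}]$. As $a$ is invertible in this quotient,
Nakayama's Lemma gives an element $b\in\fa\cap(1+a^NB_0)$ for any $N$.
Put
$$
f'=f(x_1,\dots,x_{n-1},bx_n).
$$
The substitution fixes $b$, so the ideal of the entries of $f'$
contains $b$. Modulo $b$ the row $f'$ equals $f|_{x_n=0}$. Thus
$f'\in\Um_r(B_a)$, and $f'$ tends to $f$ as $N$ grows.
\end{proof}

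Let $C$ be a cone, $v\in C\cap M$ a primitive vector, and $w$ an
integral linear form on $M$ with $w(v)>0$. We call
$C^-=C\cap\{w\le0\}$ a \emph{cut} of $C$ in each of the following two
cases.
\begin{itemize}
\item[(i)] The cone $C$ contains $-v$.
\item[(ii)] The cone $C$ is pointed, $v$ spans the only extremal ray on
which $w>0$, and the extremal rays on which $w\ge0$ are those of a
proper face $F$ of $C$.
\end{itemize}
The next lemma is a variant of Gubeladze's lemma on admissible
sequences of polytopes \cite{G88}. We give a proof because we need the
additional condition on $F$.

\begin{lemma} \label{Convex}
Let $C'\subset C$ be pointed cones. There is a sequence of cones
$C=C_1,\dots,C_s=C'$, all contained in $C$, such that each $C_{i+1}$
either contains $C_i$ or is a cut of $C_i$.
\end{lemma}

\begin{proof}
We pass to cross-sections, which are rational polytopes, and write
$\Pi\leadsto\Pi'$ if such a sequence leads from $\Pi$ to $\Pi'$ inside
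$\Pi$. This relation is transitive. We use induction on $\dim\Pi$, the
case of a point being trivial.

We first show that for each proper face $\Phi$ of $\Pi$ there is a
polytope $\Pi''$ with $\Pi\leadsto\Pi''$ and $\Pi''\cap\Phi=\emptyset$.
By induction, a sequence $(\Phi_i)$ leads from $\Phi$ to a simplex
$\Sigma$ of the same dimension. We lift it to a sequence $(\Pi_i)$ with
$\Pi_i\cap\Phi=\Phi_i$. Let $\ell\ge0$ be a rational affine function on
$\Pi$ with zero set $\Phi$. If $\Phi_{i+1}\supset\Phi_i$, take the
convex hull of $\Pi_i\cup\Phi_{i+1}$. If $\Phi_{i+1}$ is the cut
defined by $w$, extend $w$ to $\Pi$ and cut $\Pi_i$ by $w-N\ell$, with
$N$ so large that this function is negative at all vertices of $\Pi_i$
outside $\Phi$.

On reaching $\Sigma$, cut once more in the same way, taking for $w$ a
barycentric coordinate of $\Sigma$. This satisfies (ii), with $F$
corresponding to $\Sigma$. The resulting polytope meets $\Phi$ in a
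face of smaller dimension, or not at all if $\Phi$ is a point.
Repeating the argument with that face yields $\Pi''$.

Removing in this way the intersection with each facet of $\Pi$ in turn,
we arrive at a polytope in the interior of $\Pi$. It lies in $h(\Pi)$
for a homothety $h$ of rational ratio less than $1$, centered at a
rational interior point of $\Pi'$. Hence
$\Pi\leadsto h(\Pi)\leadsto h^2(\Pi)\leadsto\cdots$, and
$h^j(\Pi)\subset\Pi'$ for large $j$.
\end{proof}

We next describe a cut geometrically. Put
$C_\infty=C^--\R_{\ge0}v$. In both cases $C=C^-+\R_{\ge0}v$, and
therefore
\begin{equation} \label{E3}
C\cap C_\infty=C^-,\qquad C\cup C_\infty=C+\R v.
\end{equation}
The duals of $C$ and $C_\infty$ subdivide the dual of $C^-$ along the
hyperplane $v^\perp$. Thus $X=\Spec R[C]$ and
$X_\infty=\Spec R[C_\infty]$ glue to a toric scheme $\ov X$, with a
proper surjective morphism
$$
p:\ov X\longrightarrow Y=\Spec R[C^-],
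$$
and $p_*\cO_{\ov X}=\cO_Y$ by \eqref{E3}. Set $x=\chi^v$ and
$t=\chi^{-v}$. The complement of $X$ in $\ov X$ is the divisor $t=0$ of
$X_\infty$.

In case (i), $p$ is an isomorphism. In case (ii), fix an integral
linear form $\ell$ that is non-negative on $C$ and has zero set $F$
there. Note that $\ell(v)=0$. Let $\cI_j\subset\cO_{\ov X}$ be the
ideal spanned in each chart by the $\chi^m$ with $\ell(m)\ge j$, and
let $V\subset\ov X$ be the subscheme defined by $\cI_1$. The following
lemma holds over any Noetherian base, and we will apply it over $R_a$.

\begin{lemma} \label{Descent}
In case (ii), a vector bundle $\cE$ on $\ov X$ whose restriction to $V$
is trivial is the pullback of a vector bundle on $Y$.
\end{lemma}

\begin{proof}
Since $p_*\cO_{\ov X}=\cO_Y$, it is enough to show that $\cE$ is
trivial locally on $Y$. Let $\fj\subset R[C^-]$ be the ideal spanned by
the $\chi^m$ with $\ell(m)>0$.

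Consider such an $m\in C^-$. If $w(m)<0$, then $Nm+v\in C^-$ for large
$N$. If $w(m)=0$, write $m$ as a sum of vectors on extremal rays of
$C$. One of them lies outside $F$ and so has $w<0$. Hence a positive
multiple $\mu v$ occurs as well, and $m-\mu v\in C^-$. In either event
the face of $(C^-)^\vee$ orthogonal to $m$ lies on one side of
$v^\perp$, and is not subdivided. Thus $p$ is an isomorphism over the
complement of $V(\fj)$.

Each lattice point of $C$ or $C_\infty$ has a positive multiple that is
the sum of a lattice point of $C^-$ and a non-negative integer multiple
of $v$ or $-v$, respectively. It follows that the filtrations
$(\cI_j)$ and $(\fj^j\cO_{\ov X})$ are cofinal, and that
$V=p^{-1}(V(\fj))$ as a set. By \eqref{E3}, every monomial on
$X\cap X_\infty$ is regular on one of the two charts, so
$H^1(\ov X,\cI_j/\cI_{j+1})=0$. The sheaf $\cI_j/\cI_{j+1}$ is an
$\cO_V$-module, and so the same vanishing holds after tensoring it with
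$\cE$. By the theorem on formal functions, $H^1(\ov X,\cI_1\cE)$ has
zero $\fj$-adic completion. Hence it vanishes near $V(\fj)$.

A basis of $\cE|_V$ therefore lifts to sections of $\cE$ over the
preimage of a neighborhood of $V(\fj)$. Since $p$ is proper, these form
a basis over the preimage of a smaller neighborhood.
\end{proof}

Now fix a cone $D$. Call a cone $C\subset D$ \emph{good} if, for all
$R$, $a$ and $r$, every element of $\Um_r(R[C]^\dagger)$ lies in the
closure of $\Um_r(R_a[D])$ in $(R[D]^\dagger)^r$. Our aim is to show
that $D$ is good. Clearly a cone contained in a good cone is good.

\begin{lemma} \label{Proj}
Let $C\subset D$ be good and $B=R[C]$. Let $P$ be a projective
$B_a$-module of rank $r$, and let $f:P\to B_a$ be a map whose image
meets $1+aB$. If $P\otimes_{B_a}R_a[D]$ is free, then the row that
represents $f$ in any basis lies in the closure of $\Um_r(R_a[D])$.
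\end{lemma}

\begin{proof}
Choose a finitely generated $B$-submodule $\Lambda\subset P$ such that
$\Lambda_a=P$ and $f(\Lambda)$ is an ideal of $B$ meeting $1+aB$. Put
$\Lambda^*=\Hom_B(\Lambda,B)$ and fix $N\ge1$. By (G1) there is a
non-zero $b\in a^NR$ such that $\Lambda_b$ is free. Lemma \ref{Extend},
with $J=(a^N)$, $I=B$ and $\fa=(b)$, gives a map
$f'\in f+a^N\Lambda^*$ that is surjective modulo $b$.

In a basis of $\Lambda_b$, the map $f'$ is a row whose ideal meets
$1+bB$. We apply the definition of a good cone with $b$ in place of
$a$. A sufficiently close approximation gives a functional
$f''\in f'+bR[D]\Lambda^*$ on $\Lambda\otimes_BR[D]$ that is surjective
after inverting $b$. It is also surjective modulo $b$, and hence it is
surjective. We have $f''-f\in a^NR[D]\Lambda^*$, where $\Lambda^*$ is
finitely generated and independent of $N$. So, after inverting $a$, the
row of $f''$ tends to that of $f$ as $N$ grows.
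\end{proof}

\begin{lemma} \label{CutLemma}
Assume $(\mathrm A_c)$ for lattices of rank less than $n$. If $C^-$ is
a cut of $C\subset D$ and $C^-$ is good, then $C$ is good.
\end{lemma}

\begin{proof}
Let $R\langle x\rangle$ be the localization of $R[x]$ at the monic
polynomials. It is a Noetherian domain of the same dimension as $R$
\cite[Ch.~IV]{Lam}, in which $a$ is not a unit. Put
$$
S_\infty=(1+tR[t])^{-1}R[C_\infty],\qquad S=S_\infty[1/t].
$$
Then $S$ is the localization of $R[C]$ at the monic polynomials in $x$.
Thus $S\cong R\langle x\rangle[C_0]$, where $C_0$ is the image of $C$
in $(M/\Z v)\otimes\R$, and Lemma \ref{Orbit} applies to $S$.

In case (ii), let $\rho$ be the idempotent ring endomorphism of
$R[C+\R v]$ that fixes $\chi^m$ if $\ell(m)=0$ and kills it otherwise.
It represents restriction to $V$. It retracts $R[C]$ onto $R[F]$, fixes
$x$, and extends to $S$ and continuously to $R[C]^\dagger$ and
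$S^\dagger$. In case (i), all normalizations involving $\rho$ below are
to be omitted.

Let $f\in\Um_r(R[C]^\dagger)$. The closure of $\Um_r(R_a[D])$ is stable
under $G_r(R[C])$. So, by Lemma \ref{Orbit} for $R[F]$, we may assume
$\rho(f)=e_1$. If $f'\in R_a[C]^r$ tends to $f$, then so does
$f'-\rho(f')+e_1$. We may therefore also assume that $f$ has entries in
$R_a[C]$.

\smallskip
\emph{Step 1: a perturbation of $f$.}
By Lemma \ref{Orbit}, $f=e_1\epsilon_0$ with $\epsilon_0\in G_r(S)$.
The matrix $\rho(\epsilon_0)^{-1}\epsilon_0$ also has first row $f$.
Choose $\epsilon_1\in\GL_r(S_a)$ close to $\epsilon_0$, and put
$\epsilon=\rho(\epsilon_1)^{-1}\epsilon_1$. Then
$$
f\epsilon^{-1}=e_1+h,\qquad h\in aS^r,\qquad
\rho(\epsilon)=1,\qquad\rho(h)=0.
$$
Write $h_i=ak_it^{-L}$ with $k_i\in S_\infty$ and $L\ge1$. Choose a
monic polynomial $g_0\in R[x]$ such that $g_0e_2\epsilon$ has entries
in $R_a[C]$. For $N\ge1$, let $g\in R[x]$ be a monic multiple of $g_0$
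of degree $K\ge(N+1)L$, and set
$$
f_N=f+a^Ng\,e_2\epsilon\in R_a[C]^r.
$$
These rows tend to $f$. So it suffices to show that $f_N$ lies in the
closure of $\Um_r(R_a[D])$ whenever $N$ is so large that
$f_N\in\Um_r(R[C]^\dagger)$.

The first two entries of $f_N\epsilon^{-1}$ are $t^{-L}y$ and
$t^{-K}s$, where
$$
y=t^L+ak_1,\qquad s=a^Nu+ak_2t^{K-L},
$$
and $u=t^Kg$ is a unit of $S_\infty$. Modulo $y$ the element $t^{K-L}$
is divisible by $a^N$. Hence
\begin{equation} \label{E4}
s\equiv a^N(u+az)\pmod{yS_\infty}
\quad\text{for some $z\in S_\infty$.}
\end{equation}

\smallskip
\emph{Step 2: the zeros of $f_N$.}
We use a subscript $a$ on a scheme for the open set where $a\ne0$. Let
$Z\subset X_a$ be the zero set of $f_N$, and let $\ov Z$ be its closure
in $\ov X$. We claim that $a$ vanishes nowhere on $\ov Z$.

Suppose that $a$ vanishes at $\xi\in\ov Z$. Some element of $1+aR[C]$
vanishes on $Z$, so $\xi\notin X$. Thus $t$ vanishes at $\xi$, and
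$\xi\in\Spec S_\infty$. The point $\xi$ is a specialization of a point
$\xi'\in Z$, which then lies in $\Spec S_a$. Both $y$ and $s$ vanish at
$\xi'$. By \eqref{E4}, $u+az$ vanishes at $\xi'$, and hence at $\xi$.
This is impossible, as $u$ is a unit.

\smallskip
\emph{Step 3: extension to $\ov X_a$.}
Put $S'=S_\infty[1/as]$. Since $s\equiv a^Nu\bmod t$, the scheme
$\Spec S'$ is an intersection of affine open neighborhoods of
$\ov X_a\setminus X_a$. Over $S'[1/t]$ the second entry of
$f_N\epsilon^{-1}$ is a unit, so that $f_N=e_1\delta$ for some
$\delta\in\GL_r(S'[1/t])$. The element $\rho(s)=a^Nu$ is invertible, so
$\rho$ extends to $S'[1/t]$. Moreover,
$$
e_1\rho(\delta)=\rho(f_N)=e_1+a^Ng\,e_2=e_1\gamma
$$
for an elementary matrix $\gamma$ over $R[x]$. Replacing $\delta$ by
$\gamma\rho(\delta)^{-1}\delta$, we retain $f_N=e_1\delta$ and obtain
$\rho(\delta)=\gamma$.

Choose an open neighborhood $W$ of $\ov X_a\setminus X_a$ in $\ov X_a$
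such that $\delta$ is defined and invertible, and these identities
hold, on $W\cap X_a$. Glue the trivial bundles of rank $r$ on $X_a$ and
$W$ by means of $\delta$. This gives a bundle $\cE$ on $\ov X_a$ and a
map $\phi:\cE\to\cO$, equal to $f_N$ on $X_a$ and to $e_1$ on $W$. The
zero set of $\phi$ is $Z$. On $V_a$ the transition matrix is $\gamma$,
which is invertible on all of $X_a$. So $\cE|_{V_a}$ is trivial.

\smallskip
\emph{Step 4: descent to $Y_a$.}
By Lemma \ref{Descent}, or trivially in case (i), we have $\cE=p^*P$
for a projective $R_a[C^-]$-module $P$. The map $\phi$ is the pullback
of a map $\psi:P\to R_a[C^-]$, whose zero set is $p(Z)$. This set lies
in the closed subset $p(\ov Z)$ of $Y$, on which $a$ vanishes nowhere
by Step 2. Therefore the image of $\psi$ meets $1+aR[C^-]$. Over
$R_a[C]$, and hence over $R_a[D]$, the module $P$ has a basis in which
$\psi$ is the row $f_N$. Lemma \ref{Proj}, applied to $C^-$, completes
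the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Toric} and \ref{Approx}]
Assuming $(\mathrm S_{c-1})$, we prove $(\mathrm A_c)$ by induction on
$n$. The case $n=0$ is contained in Lemma \ref{Poly}. Let $D$ be a
cone. A cut of type (i) lowers the dimension of the largest linear
subspace of a cone, so finitely many such cuts lead from $D$ to a
pointed cone $C$. The cone $C$ contains a cone $C'$ spanned by a basis
of $M$ \cite[\S2.6]{Fulton}, and $C'$ is good by Lemma \ref{Poly}.
Following the sequence of Lemma \ref{Convex} backwards and using Lemma
\ref{CutLemma}, we find that $C$ is good. By Lemma \ref{CutLemma}
again, $D$ is good.

Thus $(\mathrm S_{c-1})$ implies $(\mathrm A_c)$, and by Lemma
\ref{Reduce} it implies $(\mathrm S_c)$. Both theorems follow by
induction on $c$.
\end{proof}

\section{The Gubeladze Conjecture}

In this section we pass from toric schemes to the ring $R[A]$ of an
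arbitrary commutative monoid $A$, written additively. The monoid need
not be finitely generated, cancellative or torsion free. By a
\emph{monomial ideal} we mean an ideal of $R[A]$ generated by elements
$b\chi^m$ with $b\in R$ and $m\in A$.

\begin{theorem} \label{Main}
Let $R$ be a Noetherian ring of dimension at most $d$, where $d\ge1$,
and let $A$ be a commutative monoid. Let $P$ and $Q$ be projective
$R[A]$-modules with $\rank P\ge\rank Q+d$ at every prime. Then, for
every monomial ideal $I$, each surjection $P/IP\to Q/IQ$ lifts to a
surjection $P\to Q$. In particular, $Q$ is a direct summand of $P$.

Consequently, a projective $R[A]$-module of constant rank $r$ is
generated by $r+d$ elements, and if $r>d$ it has a free direct summand
of rank $r-d$.
\end{theorem}

We need one more lemma, which improves the order of a congruence.

\begin{lemma} \label{Nil}
Let $\fn$ be an ideal of a ring $B$, and let $P$ and $Q$ be projective
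$B$-modules with $\rank P>\rank Q$ at every prime. If $f:P\to Q$ is
congruent to a surjection modulo $\fn$, then it is congruent to a
surjection modulo any power of $\fn$.
\end{lemma}

\begin{proof}
It suffices to treat $\fn^2$. Split the given surjection $f'$, so that
$P=Q\oplus K$ and $f'=(1,0)$. Then $f=(1+\alpha,\beta)$ with
$\alpha\in\fn\End(Q)$ and $\beta\in\fn\Hom(K,Q)$. As $K$ has positive
rank everywhere, we can write $\alpha=\sum_{i=1}^s\beta_i\gamma_i$ with
$\gamma_i\in\Hom(Q,K)$ and $\beta_i\in\fn\Hom(K,Q)$. Regard $\beta$,
$\beta_i$ and $\gamma_i$ as endomorphisms of $P$ of square zero, and
put
$$
g_0=1+\beta-\sum_i\beta_i,\qquad
g_i=(1-\gamma_i)(1+\beta_i)(1+\gamma_i).
$$
These are automorphisms congruent to $1$ modulo $\fn$, and
$f'g_i=(1+\beta_i\gamma_i,\beta_i)$ for $i\ge1$. Modulo $\fn^2$ we
therefore have
$$
f'g_0g_1\cdots g_s\equiv f'+\sum_{i=0}^sf'(g_i-1)=f. \qedhere
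$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Lift the given surjection to a map $f:P\to Q$. It is surjective modulo
an ideal generated by finitely many of the generators $b\chi^m$ of $I$.
The modules, the map $f$, these generators and a right inverse to $f$
modulo them are all defined over a finitely generated submonoid. The
rank condition persists there, since it asserts that a certain
idempotent is zero. So we may assume that $A$ and $I$ are finitely
generated.

A \emph{face} of $A$ is a submonoid $F$ such that $m+m'\in F$ implies
$m,m'\in F$. A face is generated by the generators of $A$ that it
contains, so there are finitely many faces. Let $m_F$ be the sum of
these generators. The ring $R[F]$ is the quotient of $R[A]$ by the
monomials outside $F$. Each prime $\fp$ determines the face
$\{m\mid\chi^m\notin\fp\}$, and in this way $\Spec R[A]$ is partitioned
into the strata
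$$
T_F=\Spec R[F][\chi^{-m_F}].
$$
The closed set $\Spec R[F]$ is the union of the $T_{F'}$ with
$F'\subset F$.

Order the faces so that each one comes after its subfaces. Suppose that
$f$ is surjective along all strata preceding $T_F$. The monomial
$\theta=\chi^{m_F}$ vanishes on these strata. Let $J\subset R$ be
generated by the coefficients $b$ of those generators $b\chi^m$ of $I$
for which $m\in F$. Then $J\theta^N\subset I$ for some $N\ge1$, and the
image of $I$ in $R[F]$ lies in $JR[F]$. In particular, over $R[F]$ the
map $f$ is surjective modulo $J\theta$. By induction along the
ordering, it suffices to find
$$
h\in J\theta^N\Hom_{R[A]}(P,Q)
$$
such that $f+h$ is surjective along $T_F$.

Inverting $m_F$ turns $F$ into a finitely generated abelian group
$M\times\Gamma$, with $M$ free and $\Gamma$ finite. Let $C$ be the cone
spanned by the image of $F$ in $M\otimes\R$, and put
$B=R[\Gamma][C]$. Every element of $(C\cap M)\times\Gamma$ has a
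positive multiple in the image of $F$. So $R[F]\to B$ is finite, by
Gordan's Lemma, and it becomes an isomorphism on inverting $\theta$.
Its cokernel is therefore killed by some $\theta^{N'}$. The image of
$m_F$ is interior to $C$, so $\theta B$ and $I_C$ have the same
radical.

Since $\dim R[\Gamma]=\dim R$, Theorem \ref{Toric} applies over
$R[\Gamma]$. It shows that, over $B$, the map $f$ is congruent to a
surjection modulo $JI_C$. By Lemma \ref{Nil}, it is congruent to a
surjection modulo $J\theta^{N+N'}B$. By the choice of $N'$, the
difference is the image of an element
$h\in J\theta^N\Hom_{R[A]}(P,Q)$. Then $f+h$ is surjective along
$T_F=\Spec B[1/\theta]$, as required.

For the remaining assertions, take $I=R[A]$, and then take $P$ or $Q$
to be free.
\end{proof}

\begin{remark}
Theorem \ref{Main} also holds for projective modules over
$R[A]/(\chi^m\mid m\in E)$, where $E$ is a non-empty ideal of $A$.
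Indeed, if $A/E$ is the monoid obtained by collapsing $E$ to one
element, then $R[A/E]$ is the product of this ring and $R$. The theorem
thus covers every quotient of a polynomial ring over $R$ by monomials
and differences of monomials, including all Stanley--Reisner rings.
\end{remark}

\begin{remark}
The bound cannot be lowered in general. The ring $R$ is a retract of
$R[A]$, by $\chi^m\mapsto1$. So a projective $R$-module of rank
$\dim R$ with no free summand, such as the tangent module of an
even-dimensional real sphere, has none over $R[A]$ either. The
condition $d\ge1$ is needed because $k[x^2,x^3]$ has non-free
invertible modules for every field $k$.
\end{remark}

\end{document}
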